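\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E^1}
\newcommand{\cET}{\mathcal E^{1,T}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\bB}{\mathbb B}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Uniqueness of complete extremal metrics]{On the uniqueness of complete extremal K\"ahler metrics on the complement of a divisor}
\author{Claude}
\date{Autonomous unpublished manuscript}

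\begin{document}

\begin{abstract}
Let $D$ be a simple normal crossing divisor in a compact K\"ahler manifold $X$. We prove that a K\"ahler class contains at most one Poincar\'e type extremal metric, up to automorphisms of $(X,D)$. No asymptotic model is needed: uniqueness holds among all complete extremal metrics on $X\setminus D$ with bounded Ricci curvature and finite energy. When such a metric exists, its orbit contains every finite energy minimizer of the modified $K$-energy.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
A K\"ahler metric $\om$ is \emph{extremal} in the sense of Calabi \cite{C} if the gradient $\nabla^{1,0}R$ of its scalar curvature is holomorphic. Constant scalar curvature K\"ahler (cscK) metrics are the case $\nabla^{1,0}R=0$. On a compact manifold, Berman and Berndtsson \cite{BB} proved that the $K$-energy is convex along weak geodesics, and deduced that extremal metrics are unique in their class up to automorphisms. Berman, Darvas and Lu \cite{BDL2} then showed that, if a cscK metric exists, all finite energy minimizers of the $K$-energy lie in its orbit. We prove both uniqueness statements for complete metrics on the complement of a divisor.

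\subsection{Poincar\'e type and admissible metrics}
Let $(X,\om_X)$ be a connected compact K\"ahler manifold of dimension $n$. Let $D=\sum D_j$ be a simple normal crossing divisor, and put $M=X\setminus D$. We denote by $\Aut_0^D(X)$ the identity component of the group of automorphisms preserving $D$.

A K\"ahler metric $\om=\om_X+dd^cu$ on $M$ is of \emph{Poincar\'e type} \cite{A} if the following holds in coordinates where $D=\{z_1\cdots z_k=0\}$. The metric is quasi-isometric to
\[
\sum_{j\le k}\frac{\sqrt{-1}\,dz_j\wedge d\bar z_j}{|z_j|^2\log^2|z_j|^2}+\sum_{j>k}\sqrt{-1}\,dz_j\wedge d\bar z_j,
\]
$u=O(\sum_{j\le k}\log(-\log|z_j|))$, and all derivatives of $u$ of positive order are bounded with respect to this model.

Auvray \cite{A} proved uniqueness of Poincar\'e type cscK metrics when $K_X+D$ is ample. Xu and Zheng \cite{XZ} proved it up to $\Aut_0^D(X)$ for every simple normal crossing divisor. For extremal metrics, the closest result known to us is due to Xu \cite{Xu}, and concerns smooth $D$ with $\Aut_0(D)$ trivial. Xiao \cite{Xi} established convexity of the $K$-energy with cusps on the finite energy space.

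Complete extremal metrics on $M$ need not be of Poincar\'e type \cite{AAS}. We therefore work in a class which is defined without reference to a model.

\begin{defn}\label{def:adm}
A K\"ahler metric $\om$ on $M$ is \emph{admissible} in the class $[\om_X]$ if:
\begin{enumerate}
\item $\om$ is complete and has bounded Ricci curvature;
\item $\om$ has finite energy, that is, $\om=\om_X+dd^cu$ with $u$ bounded above,
\[
\int_M\om^n=\int_X\om_X^n\qquad\text{and}\qquad\int_M|u|\,\om^n<\infty .
\]
\end{enumerate}
We then also call $u$ admissible.
\end{defn}

Poincar\'e type metrics are admissible; see Section \ref{ss:fe}. For a cscK metric, a one-sided Ricci bound implies a two-sided one.

\subsection{Main results}

\begin{thm}\label{thm:main}
Let $\om_1,\om_2$ be admissible extremal metrics in the same class. Then $\om_1=g^*\om_2$ for some $g\in\Aut_0^D(X)$.
\end{thm}

We do not assume that the two extremal vector fields agree, or that they extend to $X$.

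\begin{cor}
For every simple normal crossing divisor $D$, a K\"ahler class contains at most one Poincar\'e type extremal metric up to $\Aut_0^D(X)$. If it contains one, then all its admissible extremal metrics are of Poincar\'e type.
\end{cor}

Theorem \ref{thm:main} is deduced from a statement in which only one metric is assumed to be smooth. The group $G\subset\Aut_0^D(X)$ of reduced automorphisms, the space $\cET$ of $T$-invariant finite energy potentials and the modified $K$-energy $\cM_m$ are defined in Section \ref{s:prelim}.

\begin{thm}\label{thm:min}
Let $\om_u$ be an admissible extremal metric. Let $T\subset G$ be a compact torus which preserves $\om_u$ and whose Lie algebra contains $\im\nabla^{1,0}R$. Then $u$ minimizes the associated functional $\cM_m$ on $\cET$. Every minimizer $v\in\cET$ satisfies $\om_v=g^*\om_u$ for some $g\in G$ commuting with $T$.
\end{thm}

Such a torus always exists, and for a cscK metric it can be taken trivial.

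\begin{rem}
The volume condition in Definition \ref{def:adm} cannot be dropped. Suppose that the hyperbolic metric $\om$ on $\mathbb P^1\setminus\{0,1,\infty\}$ has the same area as $\om_X$. Then $\om$ and $\om/2$ are complete cscK metrics, and both have the form $\om_X+dd^cu$ with $u$ bounded above. We do not know whether Theorem \ref{thm:main} remains true without the Ricci bound, or without the condition $u\in L^1(\om^n)$.
\end{rem}

\subsection{Key ingredients}
The proofs in \cite{BB,XZ} perturb the $K$-energy and solve a Lichnerowicz equation. In \cite{XZ} this rests on a Hardy inequality for the cusp model and on the asymptotics of Poincar\'e type cscK metrics. Neither is available here. Instead we study the initial velocity $h$ of the geodesic from an extremal metric to another minimizer.

\begin{enumerate}
\item We move the initial point of the geodesic by a compactly supported function and apply the slope inequality. This shows that $h$ is a distributional solution of the homogeneous Lichnerowicz equation, so it is smooth.
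\item Since $h$ is only known to be integrable, we cannot integrate by parts to conclude that $\nabla^{1,0}h$ is holomorphic. We use a local argument. When the $K$-energy is affine, the truncated entropies of \cite{BB} produce a large family of subharmonic functions of complex time. If $\bar\partial\nabla^{1,0}h\ne0$ at some point, one of them violates the maximum principle. Long Li \cite{Li1,Li2} studied the affine case for $C^{1,1}$ geodesics on compact manifolds, where the obstacle is degeneration of the volume form. We need only that the degenerate set has measure $o(t)$.
\item We fix the gauge by minimizing an energy functional over the orbit, as in \cite{BB,XZ}. The same device shows that an extremal metric is invariant under a maximal torus, which is Calabi's theorem \cite{C} in the compact case.
\end{enumerate}

Section \ref{s:prelim} contains the preliminaries, and Section \ref{s:convex} treats convexity and the affine case. Steps (1) and (2) are carried out in Sections \ref{s:velocity} and \ref{s:holo}. The main theorems are proved in Section \ref{s:unique}.

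\section{Preliminaries}\label{s:prelim}

\subsection{Conventions}
We write $dd^c=\sqrt{-1}\partial\bar\partial$, $\om_v=\om_X+dd^cv$, $\Delta=\tr_\om dd^c$ and $R=\tr_\om\Ric(\om)$. We normalize $\int_X\om_X^n=1$. Lebesgue measure in a chart is $d\lambda$.

Let $\sigma_j$ be a defining section of $D_j$, with a Hermitian metric such that $\rho_j=-\log|\sigma_j|^2\ge1$. Put $|\sigma|=\prod|\sigma_j|$, and normalize the currents $[D_j]$ so that $dd^c\log|\sigma_j|^2=[D_j]-\Theta_j$ with $\Theta_j$ smooth. Set
\[
\mu=|\sigma|^{-2}\om_X^n,\qquad \theta=\Ric(\om_X)-\sum\Theta_j,\qquad \mu_P=e^{f_P}\mu,
\]
where $f_P=\mathrm{const}-2\sum\log\rho_j$ is chosen so that $\mu_P$ is a probability measure. Thus $\Ric(\mu)=\theta$ on $M$. Whenever a compact torus $T\subset\Aut_0^D(X)$ is fixed, we take $\om_X$ and the $|\sigma_j|$ to be $T$-invariant.

\subsection{Finite energy potentials}\label{ss:fe}
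Let $\cH$ be the space of smooth K\"ahler potentials on $X$. Let $\cE$ be the space of $\om_X$-psh functions $v$ with full Monge--Amp\`ere mass and $v\in L^1(\om_v^n)$, with its metric $d_1$. Condition (2) of Definition \ref{def:adm} says that $u$ extends to an element of $\cE$.

Suppose that $\om_u$ is of Poincar\'e type. For small $\eps>0$, the functions $u+\eps\log|\sigma|^2$ extend to $2\om_X$-psh functions which are bounded in $L^1(\om_X^n)$. Hence $u$ is bounded above. The volume identity follows from Gaffney's Stokes theorem \cite{Ga}, and the other conditions are immediate. So $\om_u$ is admissible.

We use the following known facts. For (P1)--(P3) see \cite{GZ,BBEGZ,Da,BDL1}.

\smallskip
\noindent(P1) An $\om_X$-psh function lying above an element of $\cE$ belongs to $\cE$. Monotone convergence in $\cE$ implies $d_1$-convergence. For every $k$, the integral $\int e^{-kv}\om_X^n$ is bounded on $d_1$-bounded sets. Let $\mathcal V$ be the linear span of $\cE$; it contains $C^\infty(X)$ and $f_P$. For $v_i\in\cE$, the integrals $\int v_0\,\om_{v_1}\wedge\dots\wedge\om_{v_n}$ are finite and $d_1$-continuous, the measures do not charge pluripolar sets, and one may integrate by parts. This remains true if one factor is a smooth closed $(1,1)$-form.

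\smallskip
\noindent(P2) Put $E(v)=\frac1{n+1}\sum_{j=0}^n\int v\,\om_v^j\wedge\om_X^{n-j}$ and
\begin{align*}
J_u(v)&=\int(v-u)\,\om_u^n-E(v)+E(u)\\
&=\frac1{n+1}\sum_{j=0}^n\int(v-u)\,(\om_u^n-\om_v^j\wedge\om_u^{n-j}).
\end{align*}
Then $J_u(v)\ge0$, with equality only if $v-u$ is constant. The functional $J$ depends only on $(\om_u,\om_v)$ and is invariant under $\Aut_0(X)$. It is symmetric and satisfies the triangle inequality, both up to a factor depending on $n$. On $\{\sup v=0\}$ it defines the same bounded sets and the same convergence as $d_1$.

\smallskip
\noindent(P3) Any $u_0,u_1\in\cE$ are joined by a finite energy geodesic $u_t$. We use the complex time
\[
\tau=\tfrac12(t+\sqrt{-1}\,s),\qquad\text{so that}\qquad t=\tau+\bar\tau,\quad\partial_\tau\partial_{\bar\tau}=\partial_t^2+\partial_s^2 .
\]
The function $U(x,\tau)=u_t(x)$ is $\om_X$-psh for $0<t<1$, and $E(u_t)$ is affine. The potential $u_t$ is $d_1$-continuous in $t$ and in the endpoints, and is monotone in the endpoints. If $u_0,u_1\in\cH$, then $\Omega=\om_X+dd^cU$ is bounded and $\Omega^{n+1}=0$. For $c\in\mathbb R$, the function $p_c=\inf_{0<t<1}(u_t-ct)$ is the largest $\om_X$-psh function below $\min(u_0,u_1-c)$. It lies in $\cE$ and increases a.e.\ to $u_0$ as $c\to-\infty$.

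\smallskip
\noindent(P4) \cite{DT} If $p$ is $\om_X$-psh, $F\in C^\infty(X)$ and $p\le F$, then $\om_p^n=(\om_X+dd^cF)^n$ on $\{p=F\}$.

\smallskip
\noindent(P5) \cite[Theorem 2]{DL1} If $u\in\cE$ and $\om_u^n\le e^{-\phi}\om_X^n$ with $\phi$ quasi-psh, then $u\ge a\phi-C_a$ for all small $a>0$.

\smallskip
\noindent(P6) \cite[Theorem 1.2]{BDL1} Every $v\in\cE$ is a $d_1$-limit of $v_j\in\cH$ such that $\Ent(\om_{v_j}^n|\mu_P)\to\Ent(\om_v^n|\mu_P)$. Here $\Ent$ is the relative entropy. The result applies because $-\log(\mu_P/\om_X^n)$ is upper semicontinuous.

\begin{lem}\label{lem:approx}
Let $u$ be admissible and invariant under a compact torus $T$. There are $T$-invariant $u_j\in\cH$ converging to $u$ in $d_1$ and in $C^\infty_{loc}(M)$.
\end{lem}
\begin{proof}
Assume $u\le0$. Take invariant $\tilde u_j\in\cH$ decreasing to $u$, and $c>0$ such that $\psi=c\log|\sigma|^2$ is $\om_X$-psh. By Dini's theorem there are compact sets $K_j$ exhausting $M$ and numbers $\eps_j\to0$ with $\tilde u_j-\eps_j<u$ on $K_j$. Choose $\delta_j\downarrow0$ so that $(1-\delta_j)u+\delta_j\psi>\tilde u_j-\eps_j$ on $K_j$.

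Let $u_j$ be a sufficiently fine regularized maximum of these two functions. It equals the first on $K_j$ and the second near $D$. Also $u-\eps_j\le u_j\le\max(\tilde u_j,(1-\delta_j)u)+o(1)$, which gives the $d_1$-convergence.
\end{proof}

\subsection{The volume form of an admissible metric}

\begin{lem}\label{lem:vol}
Let $\om=\om_u$ be admissible, with $-\Lambda\om\le\Ric(\om)\le\Lambda\om$. Write $\om^n=e^f\mu$. Then $f\in\mathcal V$, and
\[
\Lambda\om_u\pm(\theta-dd^cf)\ge0\quad\text{on }X .
\]
Moreover, for every $\eps>0$,
\begin{equation}\label{eq:vol}
u\ge\eps\log|\sigma|^2-C_\eps,\qquad \om^n\ge C_\eps^{-1}|\sigma|^{2\eps-2}\om_X^n .
\end{equation}
\end{lem}
\begin{proof}
Assume $u\le0$. On $M$ we have $\Ric(\om)=\theta-dd^cf$. So $\psi=\Lambda u+f$ is $(\Lambda\om_X-\theta)$-psh there, and $\int e^\psi\mu\le1$. Near a smooth point of $D=\{z_1=0\}$, apply the mean value inequality on polydiscs whose first radius is $|z_1|/2$ and whose other radii are fixed. It shows that $\psi$ is bounded above. Hence $\psi$ extends across the smooth part of $D$, and then across the rest, which has codimension at least two. The Skoda--El Mir and support theorems give
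\[
\Lambda\om_X-\theta+dd^c\psi=\Xi+\sum c_j[D_j],\qquad c_j\ge0,
\]
where $\Xi$ is the extension by zero of $\Lambda\om-\Ric(\om)$.

We claim that all $c_j$ vanish. First, $f\in L^1(\om^n)$. Indeed $f\le C+\Lambda|u|$, the function $f_P$ is integrable by (P1), and $(f-f_P)_-\,\om^n\le\mu_P$. Also $\Delta f=\tr_\om\theta-R$ is integrable. A complete manifold with Ricci curvature bounded below has cutoff functions $\chi_i\to1$ with $\sup|\Delta\chi_i|\to0$ \cite[Chapter I, Theorem 4.2]{SY}. Therefore $\int_M\Delta f\,\om^n=0$, and
\[
\int_M\Xi\wedge\om^{n-1}=\int_M(\Lambda\om-\theta)\wedge\om^{n-1}=[\Lambda\om_X-\theta]\cdot[\om_X]^{n-1}.
\]
By Lemma \ref{lem:approx} and Fatou's lemma, the left side is at most $[\Xi]\cdot[\om_X]^{n-1}$. Thus $\sum c_j[D_j]\cdot[\om_X]^{n-1}\le0$, which proves the claim.

Now $0\le\Xi\le2\Lambda\om_u$ gives the two inequalities of currents. In particular $2\Lambda u-\psi$ is quasi-psh, so
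\[
\Lambda u-C\le f\le C-\Lambda u .
\]
By (P1), $\psi/A\in\cE$ for large $A$, and so $f\in\mathcal V$. Finally, (P5) with $\phi=\Lambda u+\log|\sigma|^2-C$ gives $(1-a\Lambda)u\ge a\log|\sigma|^2-C_a$. This is the first part of \eqref{eq:vol}, and the second follows from the lower bound for $f$.
\end{proof}

\subsection{Holomorphic vector fields}
Let $\mathfrak g$ consist of the holomorphic vector fields on $X$ which are tangent to $D$ and annihilated by all holomorphic $1$-forms. By Hodge theory, each is of the form $\nabla^{1,0}_{\om_X}m$ with $m\in C^\infty(X,\mathbb C)$. The corresponding connected subgroup $G\subset\Aut^D_0(X)$ is closed. It acts on admissible metrics.

\begin{lem}\label{lem:proper}
For $u,v\in\cE$, the function $g\mapsto J_v(g^*\om_u)$ is continuous and proper on $G$.
\end{lem}
\begin{proof}
Continuity follows from (P2) by approximating $u$ from $\cH$. For properness, (P2) reduces us to $u=v=0$.

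Let $g^*\om_X=\om_\varphi$, with $\sup\varphi=0$ and $\varphi$ in a $d_1$-bounded set. Put $F=\log(\om_\varphi^n/\om_X^n)$. The Ricci curvature of $\om_\varphi$ is bounded by a fixed $\Lambda$. So $F+\Lambda\varphi$ is uniformly quasi-psh, and $\int e^{F+\Lambda\varphi}\om_X^n\le1$ gives $F\le C-\Lambda\varphi$. By (P1), $e^F$ is bounded in $L^2$. Ko{\l}odziej's estimate \cite{Ko} bounds $\varphi$, and hence bounds $F$ from above.

The Chern--Lu inequality and the maximum principle, applied to $\log\tr_{\om_\varphi}\om_X-A\varphi$, give $\om_\varphi\ge C^{-1}\om_X$. With the bound on $F$ we get $\om_\varphi\le C\om_X$. Now apply the Arzel\`a--Ascoli theorem to $g$ and $g^{-1}$.
\end{proof}

For a compact torus $T\subset G$, let $\mathfrak p_T$ be the space of $m\in C^\infty(X,\mathbb R)$ such that $\xi=\nabla^{1,0}_{\om_X}m$ is holomorphic and $\im\xi\in\operatorname{Lie}T$. For invariant $u$, the real function
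\[
m_u=m+\xi(u)
\]
satisfies $\nabla^{1,0}_{\om_u}m_u=\xi$. If $u\in\cH$, the extrema of $m_u$ occur at zeros of $\xi$, so $|m_u|\le\sup|m|$. By Lemma \ref{lem:approx}, this bound also holds for admissible $u$.

A \emph{Killing potential} of an admissible metric $\om$ is a real function $h\in C^\infty(M)\cap L^1(\om^n)$ such that $\nabla^{1,0}h$ is holomorphic on $M$. The scalar curvature of an admissible extremal metric is an example.

\begin{lem}\label{lem:killing}
Let $h$ be a Killing potential of an admissible metric $\om=\om_u$, and let $\xi=\nabla^{1,0}h$.
\begin{enumerate}
\item The field $\xi$ extends to an element of $\mathfrak g$, and $\im\xi$ generates a compact torus in $G$ preserving $\om$.
\item If $T\subset G$ is a compact torus preserving $\om$ and $\im\xi\in\operatorname{Lie}T$, then $h=m_u$ for some $m\in\mathfrak p_T$. In particular $h$ is bounded.
\item Let $g_s$ be the flow of $\re\xi$, and put $u^s=u+\int_0^sh\circ g_r\,dr$. Then $\om_{u^s}=g_s^*\om$ and $\frac d{ds}\big|_{0}E(u^s)=\int h\,\om^n$.
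\end{enumerate}
\end{lem}
\begin{proof}
(1) We first show that $|\xi|_\om$ is integrable. Since $J\nabla h$ is a Killing field, Bochner's formula gives $\Delta|\nabla h|^2\ge c|\nabla^2h|^2-C|\nabla h|^2$. Let $r\le1$, and let $\chi$ be a standard cutoff on the ball $B=B(x,2r)$. Integration by parts gives
\begin{align*}
\int\chi^4|\nabla^2h|^2&\le Cr^{-2}\int\chi^2|\nabla h|^2,\\
\int\chi^2|\nabla h|^2&\le C\int|h|\big(\chi^2|\nabla^2h|+r^{-1}\chi|\nabla h|\big).
\end{align*}
Hence $\int\chi^2|\nabla h|^2\le Cr^{-2}\int_Bh^2$. The mean value inequality \cite{LS} for $|\nabla h|^2$ now yields
\[
\sup_{B(x,r/2)}\big(|h|+r|\nabla h|\big)\le C\Big(\frac1{|B|}\int_Bh^2\Big)^{1/2}.
\]
The usual iteration with local volume doubling lowers the exponent from $2$ to $1$, as in \cite{LS}. So $|\nabla h|(x)$ is at most $C$ times the average of $|h|$ on $B(x,1)$. By Fubini's theorem and doubling, $|\nabla h|\in L^1(\om^n)$.

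We have $|\xi|_{\om_X}^2\le|\xi|_\om^2\tr_\om\om_X$, and $\tr_\om\om_X$ is integrable. H\"older's inequality gives $\int|\xi|_{\om_X}^{2/3}\om^n<\infty$. By \eqref{eq:vol} and the mean value inequality on polydiscs, $|\xi|_{\om_X}=O(|z_1|^{-3\eps})$ near smooth points of $D=\{z_1=0\}$. Thus $\xi$ extends to $X$. The Killing field $\im\xi$ is complete on $M$, so $\xi$ is tangent to $D$.

Let $\alpha$ be a holomorphic $1$-form on $X$. Then $\alpha(\xi)$ is constant and $|\alpha|_\om\in L^2(\om^n)$. Gaffney's theorem for $\arctan(h)\,\alpha\wedge\om^{n-1}$ gives $\int\alpha(\xi)(1+h^2)^{-1}\om^n=0$. Hence $\xi\in\mathfrak g$. The stabilizer of $\om$ in $G$ is compact by Lemma \ref{lem:proper}, which completes the proof of (1).

(2) Since $\om_X$ is $T$-invariant, so is $u$, and $\xi$ has a real potential $m$ for $\om_X$. The function $h-m_u$ is real and holomorphic on $M$, so it is a constant. We absorb it into $m$.

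(3) The first identity follows from $\mathcal L_{\re\xi}\om=dd^ch$. By (P2),
\[
\int(u^s-u)\,g_s^*\om^n\le E(u^s)-E(u)\le\int(u^s-u)\,\om^n .
\]
Divide by $s$, change variables on the left, and use dominated convergence.
\end{proof}

\subsection{Energy functionals}
For $v\in\cE$ set $E^\theta(v)=\sum_{j=0}^{n-1}\int v\,\theta\wedge\om_v^j\wedge\om_X^{n-1-j}$ and
\[
\cM(v)=\Ent(\om_v^n|\mu_P)+\int f_P\,\om_v^n-E^\theta(v)\in(-\infty,+\infty].
\]
The first term is lower semicontinuous for $d_1$, and the others are continuous.

Let $T\subset G$ be a compact torus and $m\in\mathfrak p_T$. On invariant elements of $\cH$, define $E_m$ by $E_m(0)=0$ and $dE_m|_v(w)=\int w\,m_v\,\om_v^n$. It extends $d_1$-continuously to the space $\cET$ of invariant elements of $\cE$, and it is affine along geodesics there \cite{BB,BWN,AJL}. The \emph{modified $K$-energy} is
\[
\cM_m=\cM+E_m .
\]
In Theorem \ref{thm:min}, $m$ is determined by $R=m_u$, using Lemma \ref{lem:killing}. If $m$ is the mean scalar curvature, $\cM_m$ is the $K$-energy of the pair $(X,D)$.

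\begin{lem}\label{lem:expand}
Let $u\in\cET$ be admissible and $v\in\cET$. Then
\begin{gather}
\Big|E_m(v)-E_m(u)-\int(v-u)\,m_u\,\om_u^n\Big|\le\sup|m|\cdot J_u(v),\label{eq:Em}\\
\cM(v)-\cM(u)\ge\Ent(\om_v^n|\om_u^n)-\int(v-u)R_u\,\om_u^n-(n+1)\Lambda J_u(v).\label{eq:M}
\end{gather}
\end{lem}
\begin{proof}
Put $w=v-u$. Suppose first that $u,v\in\cH$. At a point $\varphi$ of the affine segment between them, the second derivatives of $E_m$ and $E$ are $-\int m_\varphi|\partial w|^2\om_\varphi^n$ and $-\int|\partial w|^2\om_\varphi^n$. This gives \eqref{eq:Em}. For admissible $u$, use Lemma \ref{lem:approx}. The integrals converge because the positive densities $(1+|u_j|)\om_{u_j}^n$ converge pointwise and in total mass. General $v$ follows by continuity.

For \eqref{eq:M}, let $f$ be as in Lemma \ref{lem:vol}. Since $f,f_P\in\mathcal V$, the number $\cM(u)$ is finite and
\[
\cM(v)=\Ent(\om_v^n|\om_u^n)+\int f\,\om_v^n-E^\theta(v).
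\]
Integrating by parts,
\[
\cM(v)-\cM(u)=\Ent(\om_v^n|\om_u^n)-\sum_{j=0}^{n-1}\int w\,(\theta-dd^cf)\wedge\om_v^j\wedge\om_u^{n-1-j}.
\]
The current $\Xi'=\Lambda\om_u+\theta-dd^cf$ is positive, and therefore
\[
\int w\,\Xi'\wedge(\om_u^{n-1}-\om_v^j\wedge\om_u^{n-1-j})\ge0 .
\]
Indeed, keep $\Xi'$ fixed and replace $u,v$ by decreasing approximations from $\cH$. The integral becomes a sum of nonnegative Dirichlet integrals, and it converges by (P1). Summing over $j$ and using (P2), we obtain \eqref{eq:M}.
\end{proof}

Taking $v=u+1$ in \eqref{eq:Em} shows that $\int m_u\om_u^n=\int m\,\om_X^n$. Let $G_T$ be the identity component of the centralizer of $T$ in $G$. If $g\in G_T$ and $\om_{u'}=g^*\om_u$, then
\begin{equation}\label{eq:equiv}
m_{u'}=m_u\circ g,
\end{equation}
because both sides have the same gradient and the same integral.

\section{Convexity of the K-energy}\label{s:convex}

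Part (1) below is contained in \cite{Xi}. We include its proof because part (2) uses the same approximation.

\begin{prop}\label{prop:convex}
Let $u_t$ be a finite energy geodesic with $\cM(u_0),\cM(u_1)<\infty$.
\begin{enumerate}
\item The function $\cM(u_t)$ is convex on $[0,1]$.
\item Suppose that it is affine. Write $\om_{u_t}^n=e^{\Psi_t}\om_X^n$ and $Z_t=\{\Psi_t=-\infty\}$. Let $Q$ be an open subset of the strip $\{0<t<1\}$, and let $k>0$ satisfy $k\om_X\ge\theta$. Let $b$ be a $(k\om_X-\Ric(\om_X))$-psh function on $X\times Q$ which is bounded above. Then
\[
P(\tau)=\int_{X\setminus Z_t}e^{b-ku_t}\om_X^n
\]
is subharmonic on $Q$ in the sense of distributions.
\end{enumerate}
\end{prop}
\begin{proof}
Put $S_b(\tau)=\int(b-ku_t-\Psi_t)_+\,\om_{u_t}^n$.

\emph{Step 1: endpoints in $\cH$.} We show that $\cM(u_t)+S_b$ is subharmonic, following \cite[Sections 2--3]{BB}. Set
\[
F=\Psi_t+\log|\sigma|^2,\qquad B=\max(b+\log|\sigma|^2,-N)-kU .
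\]
Then $B$ is bounded and $dd^cB\ge\theta-k\Omega$.

On a coordinate ball, let $\phi_t$ be the local potential of $\om_{u_t}$. Let $K_\ell$ be the Bergman kernel, on the diagonal, of the weight $e^{-\ell\phi_t}$. The function $\log K_\ell$ is psh in $(z,\tau)$ \cite{Be}. For a dimensional constant $c_n$, the measures $c_n\ell^{-n}K_\ell e^{-\ell\phi_t}d\lambda$ have locally uniformly bounded densities and converge to $\om_{u_t}^n$ in $L^1_{loc}$ \cite[Theorem 2.1]{BB}. Write them as $e^{F_\ell}\mu$.

Then $dd^cF_\ell\ge\theta-\ell\Omega$, and for $\ell\ge k$ the same inequality holds for $\max(F_\ell,B)$. Wedge with $\Omega^n$, use $\Omega^{n+1}=0$, and let $\ell\to\infty$. By bounded convergence,
\[
dd^c\big(\max(F,B)\,\Omega^n\big)\ge\theta\wedge\Omega^n .
\]
The push-forward of the right side to $Q$ is $dd^cE^\theta(u_t)$. So $\int\max(F,B)\om_{u_t}^n-E^\theta(u_t)$ is subharmonic. Letting $N\to\infty$ proves the assertion.

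Take $k$ large and let $b$ be a constant tending to $-\infty$. We find that $\cM(u_t)$ is convex in the sense of distributions. It is also continuous on $[0,1]$. Indeed, $\int\Psi_t\,\om_{u_t}^n$ is continuous by \cite{BB}, and $\int\log|\sigma|^2\om_{u_t}^n$ is continuous because the densities are uniformly bounded and weakly continuous in $t$.

\emph{Step 2: general endpoints.} Approximate $u_0$ and $u_1$ as in (P6), and let $u^j_t$ be the corresponding geodesics. Then
\[
\cM(u_t)\le\liminf_j\cM(u_t^j)\le\limsup_j\cM(u_t^j)\le(1-t)\cM(u_0)+t\cM(u_1).
\]
Applying this on subintervals proves (1).

If $\cM(u_t)$ is affine, then $\cM(u_t^j)\to\cM(u_t)$ for every $t$. Hence the entropies of $\nu_j=\om_{u_t^j}^n$ converge to that of $\nu=\om_{u_t}^n$. With $\bar\nu_j=(\nu_j+\nu)/2$, Pinsker's inequality gives
\[
c\|\nu_j-\nu\|_{L^1}^2\le\Ent(\nu_j|\mu_P)+\Ent(\nu|\mu_P)-2\Ent(\bar\nu_j|\mu_P).
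\]
By lower semicontinuity of the entropy, $\nu_j\to\nu$ in $L^1$.

Let $S^j_b$ be the function $S_b$ of the geodesic $u_t^j$. Its integrand with respect to $\om_X^n$ is at most $e^{b-ku_t^j}$, which is bounded in $L^2$ by (P1). Therefore $S_b^j\to S_b$ boundedly. Since $\cM(u_t)$ is affine, $S_b$ is subharmonic. Finally $\int_{\mathbb R}(x-c)_+e^c\,dc=e^x$, and so
\[
P=\int_{\mathbb R}S_{b-c}\,e^c\,dc .
\]
This proves (2).
\end{proof}

\section{The initial velocity and the Lichnerowicz operator}\label{s:velocity}

Let $u$ be admissible, let $v\in\cE$, and let $u_t$ be the geodesic from $u$ to $v$. By convexity in $t$, the quotient $(u_t-u)/t$ decreases on $M$ as $t\downarrow0$. Its limit $h$ is the \emph{initial velocity}, and $h\le v-u$. The use of contact sets in the next proof follows Di Nezza and Lu \cite{DL2}.

\begin{lem}\label{lem:h}
We have $h\in L^1(\om_u^n)$ and $\int h\,\om_u^n=E(v)-E(u)$. Consequently
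\[
J_u(u_t)=\int(u_t-u-th)\,\om_u^n=o(t).
\]
\end{lem}
\begin{proof}
By (P2), $t(E(v)-E(u))\le\int(u_t-u)\om_u^n$. Monotone convergence gives $\int h\,\om_u^n\ge E(v)-E(u)$, and so $h$ is integrable.

For the converse, use the envelopes $p_c$ of (P3). On $M$ we have $\{p_c=u\}=\{h\ge c\}$. Apply (P4) with $F=\chi u+(1-\chi)\sup u$, for cutoffs $\chi\in C_c^\infty(M)$. This shows that $\om_{p_c}^n=\om_u^n$ on that set. For $\delta>0$, the function $p_{c-\delta}-p_c$ takes values in $[0,\delta]$ and vanishes on that set. Hence $e(c)=E(p_c)$ is Lipschitz and
\[
e(c)-e(c-\delta)\ge\int(p_c-p_{c-\delta})\,\om_{p_c}^n\ge-\delta\,\om_u^n(h<c).
\]
Since $e(-\infty)=E(u)$ and $e(c)+c\le E(v)$, integration in $c$ gives
\[
E(v)-E(u)\ge\int_0^\infty\om_u^n(h\ge c)\,dc-\int_{-\infty}^0\om_u^n(h<c)\,dc=\int h\,\om_u^n .\qedhere
\]
\end{proof}

Now let $u,v\in\cET$ with $\cM(v)<\infty$, and let $m\in\mathfrak p_T$. Apply Lemma \ref{lem:expand} to $u$ and $u_t$, divide by $t$, and use convexity and Lemma \ref{lem:h}. We obtain the slope inequality
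\begin{equation}\label{eq:slope}
\cM_m(v)-\cM_m(u)\ge\int h\,(m_u-R_u)\,\om_u^n+\limsup_{t\to0}\frac{\Ent(\om_{u_t}^n|\om_u^n)}t .
\end{equation}

\begin{prop}\label{prop:smooth}
Suppose that $u\in\cET$ is admissible and $R_u=m_u$. Then $u$ minimizes $\cM_m$ on $\cET$. If $v$ is another minimizer, then:
\begin{enumerate}
\item $\cM(u_t)$ is affine and $\om_u^n(Z_t)=o(t)$;
\item $h$ agrees a.e.\ with a smooth $T$-invariant function on $M$.
\end{enumerate}
\end{prop}
\begin{proof}
Minimality follows from \eqref{eq:slope}. If $v$ is a minimizer, then $\cM_m(u_t)$ is constant, so $\cM(u_t)$ is affine. Also \eqref{eq:slope} shows that $\Ent(\om_{u_t}^n|\om_u^n)=o(t)$. By Jensen's inequality, this entropy is at least $-\log(1-\om_u^n(Z_t))$. This proves (1).

Let $\varphi\in C_c^\infty(M)$ be $T$-invariant. For small $\eps$ of either sign, $u+\eps\varphi$ is admissible. Let $h^\eps$ be the initial velocity of the geodesic from $u+\eps\varphi$ to $v$. We claim that $h^\eps\to h$ in $L^1(\om_u^n)$.

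By monotonicity in the endpoints, for every $t>0$,
\[
h^\eps\le\frac{u_t-u}t+\frac{2|\eps|\sup|\varphi|}t .
\]
Letting $\eps\to0$ and then $t\to0$, we get $\int(h^\eps-h)_+\,\om_u^n\to0$. On the other hand, Lemma \ref{lem:h} gives $\int h^\eps\om_{u+\eps\varphi}^n\to\int h\,\om_u^n$, and $\om_{u+\eps\varphi}^n/\om_u^n\to1$ uniformly. So the negative parts also tend to zero, which proves the claim.

Put $L\varphi=\Delta^2\varphi+\langle\Ric(\om_u),dd^c\varphi\rangle+\re\xi(\varphi)$, where $\xi=\nabla^{1,0}R_u$. On invariant functions this is the Lichnerowicz operator. We have
\[
(m_{u+\eps\varphi}-R_{u+\eps\varphi})\,\om_{u+\eps\varphi}^n=(\eps L\varphi+O(\eps^2))\,\om_u^n ,
\]
and both sides vanish outside the support of $\varphi$. Since $v$ is a minimizer, \eqref{eq:slope} at $u+\eps\varphi$ gives
\[
0\ge\cM_m(v)-\cM_m(u+\eps\varphi)\ge\eps\int h^\eps L\varphi\,\om_u^n-C\eps^2 .
\]
Both signs of $\eps$ are allowed, so $\int h\,L\varphi\,\om_u^n=0$. Since $h$ and $L$ are $T$-invariant, averaging extends this to all $\varphi\in C_c^\infty(M)$. Elliptic regularity proves (2).
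\end{proof}

\section{Holomorphy of the initial velocity}\label{s:holo}

\begin{prop}\label{prop:holo}
Let $u_t$ be a finite energy geodesic starting at an admissible $u$. Suppose that $\cM(u_t)$ is finite and affine, that $\om_u^n(Z_t)=o(t)$, and that $h$ agrees a.e.\ with a smooth function on $M$. Then $V=\nabla^{1,0}h$ is holomorphic.
\end{prop}
\begin{proof}
Suppose that $\bar\partial V\neq0$ at the centre of a coordinate ball $\bB=\{|z|<1\}\Subset M$. Norms refer to $\om_u$. Integrals with no measure indicated are over $\bB$ with respect to $d\lambda$, and $\dv V=\partial_jV^j$. Write $\om_X=dd^cq$ near $\overline\bB$, and put
\[
\phi_t=q+u_t,\qquad W_t=u_t-u-th,\qquad Y_t=W_t-\tfrac12t^2|V|^2 .
\]
The function $W_t$ is nondecreasing in $t$, and
\begin{equation}\label{eq:W}
0\le W_t\le Ct\ \text{ on }\bB,\qquad\int W_t=o(t).
\end{equation}
The lower bound holds everywhere because it holds a.e.\ and $u_t$ is quasi-psh.

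Let $\chi=(1-4|z|^2)_+^{240}$, and fix $\delta,c>0$ with $\int\chi(|\bar\partial V|^2-\delta)=2c$. For small $\eps>0$ set
\begin{gather*}
k=\eps^{-1/4},\qquad A=\eps^{-1/20},\qquad e^a=\chi+\eps^3,\\
Q=\{0<t<\eps,\ |s|<\eps\}.
\end{gather*}
Constants $C$ do not depend on $\eps$. Since $|\nabla^j\chi|\le C\chi^{1-j/240}$, the derivatives of $a$ of orders $1$ to $4$ are bounded by $CA$. Define
\begin{gather*}
r=\dv V+V(a),\qquad p=2\re\bar V(r)-a_{j\bar l}V^j\bar V^l+\delta,\\
\gamma=\tau r+\bar\tau\bar r+|\tau|^2p .
\end{gather*}
The $C^2$ norms of $r$ and $p$ are at most $CA$.

\smallskip
\emph{Step 1: a subharmonic function.} We claim that
\[
\beta=k\big(\phi_0+th+\tfrac12t^2|V|^2\big)+a+\gamma
\]
is psh on $\bB\times Q$. Write a tangent vector as $\kappa(\partial_\tau-V)+\zeta$, with $\zeta$ tangent to $\bB$. At $t=0$, the Levi form of the expression in brackets is $|\zeta|^2$. At $\tau=0$, the Levi form of $a+\gamma$ on $\partial_\tau-V$ is $\delta$, by the choice of $p$. So the Levi form of $\beta$ is at least
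\[
k|\zeta|^2+\delta|\kappa|^2-CA(|\zeta|^2+|\kappa||\zeta|)-Ck\eps(|\kappa|^2+|\zeta|^2).
\]
This is nonnegative for small $\eps$, since $A^2=o(k)$ and $k\eps\to0$.

Fix $k_0>0$ with $k_0\om_X\ge\Ric(\om_X)$. Define densities $f_1,f_2$ by
\[
f_1\,\om_u^n=e^{\beta-k\phi_t}d\lambda=e^{a+\gamma-kY_t}d\lambda,\qquad f_2\,\om_u^n=C_0\eps^3e^{-k_0u_t}\om_X^n ,
\]
where $f_1$ is extended by zero outside $\bB$. For $\frac12\le|z|<1$ we have $e^{a+\gamma-kY_t}\le2\eps^3$. Since $u_t$ is bounded above, we can fix $C_0$ so that $f_2>f_1$ there.

Write $f_i\om_u^n=e^{b_i-ku_t}\om_X^n$. Then
\[
b_1=\beta-kq+\log(d\lambda/\om_X^n),\qquad b_2=(k-k_0)U+\mathrm{const}.
\]
Both are $(k\om_X-\Ric(\om_X))$-psh, on $\bB\times Q$ and $X\times Q$ respectively, and their maximum glues to such a function on $X\times Q$. By Proposition \ref{prop:convex},
\[
P(\tau)=\int_{X\setminus Z_t}\max(f_1,f_2)\,\om_u^n
\]
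is subharmonic on $Q$.

\smallskip
\emph{Step 2: a superharmonic function.} Put $\Gamma(\tau)=\int e^{a+\gamma}$. On $Q$,
\[
\partial_\tau\partial_{\bar\tau}\Gamma=\int(p+|r|^2)e^a+O(A^3\eps).
\]
We integrate by parts twice. The boundary terms are $O(\eps^3)$, since $e^a=\eps^3$ near $\partial\bB$. As $re^a=\dv(e^aV)$, we have $\int|r|^2e^a=-\int\bar V(r)e^a+O(\eps^3)$. Also
\[
\big(\bar V(r)-a_{j\bar l}V^j\bar V^l\big)e^a=\bar V^l\,\partial_j\big(e^a\partial_{\bar l}V^j\big).
\]
Because $V$ is a gradient, $\partial_{\bar l}V^j\,\partial_j\bar V^l=|\bar\partial V|^2$. Therefore
\[
\int(p+|r|^2)e^a=\int(\delta-|\bar\partial V|^2)e^a+O(\eps^3)=-2c+O(\eps^3).
\]
For small $\eps$ we conclude that
\begin{equation}\label{eq:lap}
(\partial_t^2+\partial_s^2)(P-\Gamma)\ge c\quad\text{on }Q .
\end{equation}

\emph{Step 3: an upper bound for $P$.} The function $\phi_t(z)$ is psh in $(z,\tau)$. Its Levi form on $\partial_\tau-V$ is the nonnegative distribution
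\[
\ddot\phi_t-2\re V(\dot\phi_t)+(\phi_t)_{j\bar l}V^j\bar V^l .
\]
Insert $\phi_t=\phi_0+th+W_t$, multiply by $\chi$ and integrate over $\bB$. We have $V(h)=|V|^2$, and the term containing $(th+W_t)_{j\bar l}$ is $O(t)$ after two integrations by parts. Thus, as distributions in $t$,
\[
\Big(\int\chi Y_t\Big)''+2\Big(\int W_t\re\dv(\chi V)\Big)'\ge-Ct .
\]
It follows that
\[
\int\chi Y_t+2\int_0^t\Big(\int W_{t'}\re\dv(\chi V)\Big)dt'+Ct^3
\]
is convex. By \eqref{eq:W} it is $o(t)$ at $0$, so it is nonnegative.

Put $y=\int e^aY_t$, for $t\le\eps$. We have $|\dv(\chi V)|\le CAe^a$, and both $\int e^aW_t$ and $\int e^a|Y_t|$ are at most $y+C\eps^2$. Since $W_t$ is nondecreasing, we get $y\ge-C\eps^3-CA\eps(y+C\eps^2)$. Hence
\[
y\ge-CA\eps^3 .
\]
Next, $|\gamma|\le CA\eps$ and $|kY_t|\le Ck\eps$, so $e^{\gamma-kY_t}\le e^\gamma-kY_t+Ck^2\eps|Y_t|$. Therefore
\[
\int_Xf_1\,\om_u^n\le\Gamma-(k-Ck^2\eps)\,y+Ck^2\eps^3\le\Gamma+C\eps^{5/2}.
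\]
By (P1), $\int_Xf_2\,\om_u^n\le C\eps^3$. We obtain a constant $C_1$, independent of $\eps$, with
\begin{equation}\label{eq:K}
K:=C_1\eps^{5/2}+\Gamma-P\ge0\quad\text{on }Q .
\end{equation}

\emph{Step 4: behaviour at $t=0$.} Here $\eps$ is fixed, and the terms $o(t)$ are uniform in $s$. Define $P$ and $K$ at $t=0$ by the same formulas. Then $K(t,s)\to K(0,s)$ boundedly as $t\to0$. Since $Y_0=0$, we have $P(0,s)\ge\Gamma(0,s)$.

We abbreviate $f_i(t,s)$ to $f_i(t)$. By \eqref{eq:vol}, $f_2(0)\le C\eps^3$ on $M$. By \eqref{eq:W} and $u_t-u\le t|u_1-u|$,
\[
|f_1(t)-f_1(0)|\le Ckt\,f_1(0),\qquad f_2(t)\ge f_2(0)\big(1-k_0t|u_1-u|\big).
\]
Considering separately the points where $f_1(0)\ge f_2(0)$ and those where $f_1(0)<f_2(0)$, we find
\[
\max(f_1,f_2)(t)\ge\max(f_1,f_2)(0)+f_1(t)-f_1(0)-C\eps^3t\,(k+|u_1-u|).
\]
Integrate this over $X\setminus Z_t$. The first three terms on the right are bounded and $\om_u^n(Z_t)=o(t)$, so omitting $Z_t$ changes their integrals by $o(t)$. Also $\int_Xf_1(t)\om_u^n=\Gamma(t,s)+o(t)$ by \eqref{eq:W}, and $u_1-u\in L^1(\om_u^n)$. Hence
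\begin{equation}\label{eq:cauchy}
K(0,s)\le C_1\eps^{5/2},\qquad K(t,s)\le K(0,s)+Ck\eps^3t+o(t).
\end{equation}

\emph{Step 5: the contradiction.} Let $\eta(s)$ be the multiple of $(1-4s^2)_+^4$ with integral $1$. It satisfies $\eta''\ge-C_2\eta$ for some $C_2>0$. Put $F(t)=\int_{\mathbb R}K(t,\eps s)\eta(s)\,ds$. By \eqref{eq:lap} and \eqref{eq:K},
\[
F\ge0,\qquad F''\le-c+C_2\eps^{-2}F\quad\text{on }(0,\eps).
\]
As $F$ is bounded, it is semiconcave after a change on a null set. By Step 4, $F(0^+)\le C_1\eps^{5/2}$ and $F'(0^+)\le Ck\eps^3$. As long as $F<c\eps^2/(2C_2)$, we have $F''\le-c/2$, and so
\[
F(t)\le C_1\eps^{5/2}+C\eps^{11/4}t-\tfrac c4t^2 .
\]
For small $\eps$ the right side stays below $c\eps^2/(2C_2)$, so this bound holds on all of $(0,\eps)$. It is negative near $t=\eps$, which contradicts $F\ge0$.
\end{proof}

\section{Uniqueness of admissible extremal metrics}\label{s:unique}

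Fix $u$ and $T$ as in Theorem \ref{thm:min}, with $R_u=m_u$. Let $\mathcal O=\{g^*\om_u:g\in G_T\}$. By \eqref{eq:equiv}, each $\om_{u'}\in\mathcal O$ is admissible and $T$-invariant, and satisfies $R_{u'}=m_{u'}$. Hence $u'$ minimizes $\cM_m$.

Let $v$ be any minimizer, and let $h$ be the initial velocity from $u'$ to $v$. Lemma \ref{lem:h} and Propositions \ref{prop:smooth} and \ref{prop:holo} show that
\begin{equation}\label{eq:key}
\begin{gathered}
h\text{ is a $T$-invariant Killing potential of }\om_{u'},\\
h\le v-u'\ \text{ a.e.},\qquad\int h\,\om_{u'}^n=E(v)-E(u').
\end{gathered}
\end{equation}

\subsection{Gauge fixing}

\begin{lem}\label{lem:gauge}
For every $v\in\cE$, the functional $J_v$ attains its minimum on $\mathcal O$. At a minimum $\om_{u'}$, every $T$-invariant Killing potential $h$ satisfies
\[
\int h\,\om_v^n=\int h\,\om_{u'}^n .
\]
\end{lem}
\begin{proof}
The minimum exists by Lemma \ref{lem:proper}. The flow of $\re\nabla^{1,0}h$ lies in $G_T$. By Lemma \ref{lem:killing}, $h$ is bounded and the derivative of $J_v$ along this flow is $\int h\,(\om_v^n-\om_{u'}^n)$.
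\end{proof}

\subsection{Proof of Theorem \ref{thm:min}}
Proposition \ref{prop:smooth} shows that $u$ is a minimizer. Let $v$ be another one. It has finite entropy, so $\om_v^n$ is absolutely continuous. Choose $\om_{u'}\in\mathcal O$ minimizing $J_v$, and let $h$ be as in \eqref{eq:key}. By Lemma \ref{lem:gauge},
\[
J_v(u')=\int(u'-v)\,\om_v^n+\int h\,\om_{u'}^n=\int(u'-v+h)\,\om_v^n\le0 .
\]
Hence $\om_v=\om_{u'}\in\mathcal O$.\qed

\subsection{Maximal tori}

\begin{prop}\label{prop:torus}
Let $\om_u$ and $T$ be as above, and let $T'\supset T$ be a compact torus in $G$. Then some element of $\mathcal O$ is $T'$-invariant.
\end{prop}
\begin{proof}
Take $\om_X$ to be $T'$-invariant, and let $\om_{u'}$ minimize $J_0$ on $\mathcal O$. Let $g\in T'\subset G_T$ and $v=u'\circ g$. Then $\om_v\in\mathcal O$, so $v$ minimizes $\cM_m$. Moreover $E(v)=E(u')$ and $\int(v-u')\om_X^n=0$.

With $h$ as in \eqref{eq:key}, Lemma \ref{lem:gauge} gives
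\[
\int h\,\om_X^n=\int h\,\om_{u'}^n=0=\int(v-u')\,\om_X^n .
\]
Since $h\le v-u'$, equality holds a.e. Thus $J_{u'}(v)=\int(v-u'-h)\,\om_{u'}^n=0$, that is, $g^*\om_{u'}=\om_{u'}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
By Lemma \ref{lem:killing}, the extremal field of $\om_i$ generates a compact torus in $G$ which preserves $\om_i$. By Proposition \ref{prop:torus}, after moving $\om_i$ by $G$, it is preserved by a maximal compact torus containing this one. Maximal compact tori of the connected Lie group $G$ are conjugate. So we may assume that $\om_i=\om_{v_i}$, with $v_1,v_2\in\cET$ for a single torus $T$, and that
\[
R_{v_i}=(m_i)_{v_i},\qquad m_1,m_2\in\mathfrak p_T .
\]

We show that $m=m_2-m_1$ vanishes. Let $g_s\in G_T$ be the flow associated with the Killing potential $h=m_{v_1}$ of $\om_1$. Let $v_1^s$ be the potentials given by Lemma \ref{lem:killing}(3). They all minimize $\cM_{m_1}$, so $\cM_{m_1}(v_1^s)$ is constant. The functional $\cM_{m_2}$ is bounded below, since $v_2$ minimizes it. Hence $E_m(v_1^s)$ is bounded below for $s\in\mathbb R$.

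On the other hand, Lemma \ref{lem:killing}(3) gives $J_{v_1^s}(v_1^{s+\delta})=o(\delta)$. By \eqref{eq:Em} and \eqref{eq:equiv},
\[
\frac d{ds}E_m(v_1^s)=\int(h\circ g_s)^2\,g_s^*\om_1^n=\int h^2\,\om_1^n .
\]
Therefore $h=0$, and so $m=0$.

Thus $v_1$ and $v_2$ minimize the same functional on $\cET$. By Theorem \ref{thm:min}, $\om_1=g^*\om_2$ for some $g\in G\subset\Aut_0^D(X)$.\qed

\end{document}
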